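\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\E{\mathbb E}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\s{\sigma}
\def\e{\varepsilon}
\def\CC{\mathcal C}
\def\EE{\mathcal E}
\def\FF{\mathcal F}
\def\NN{\mathcal N}
\def\dd{\,{\rm d}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{Unconditional convergence of mean-field training for one-hidden-layer neural networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that unregularized training of a one-hidden-layer neural network in the mean-field scaling reaches a global minimum of the quadratic loss, without assuming that the flow has a limit or stays bounded. The result holds for every finite set of inputs, almost every vector of labels, Gaussian initial weights of any variance, and sigmoids with power-law tails such as arctan and softsign. Both the loss and the weights converge exponentially fast. For stochastic gradient descent with $n$ neurons and step size $1/n$, the probability of failing to interpolate, or of ever departing from the mean-field flow, is exponentially small in $n$. The proof combines a Sard theorem at infinity with an escape region that withstands large perturbations on a set of times of density zero.
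\end{abstract}

\maketitle

\section{Introduction}\label{sec:int}

Wide neural networks trained by stochastic gradient descent (SGD) routinely fit their training data, although the loss is not convex in the weights. This is well understood in scalings where the neurons barely move and training is close to a kernel method \cite{du,lazy}. In the mean-field scaling, the neurons travel a distance of order one and the network learns its features. As the width grows, SGD for a network with one hidden layer then approaches a Wasserstein gradient flow on the space of weight distributions \cite{cb,mmn,rve,siri}. Hirsch and Willhalm \cite{hw}, who derive the large deviations around this limit on a bounded time interval, organize the subject around three questions, which we paraphrase as follows.
\begin{itemize}[leftmargin=0.9cm]
\item[Q1] In which sense does the flow of measures describe SGD in a wide network?
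\item[Q2] If the flow has a limit at large times, does this limit minimize the loss?
\item[Q3] Under which conditions does the flow converge at all?
\end{itemize}

Chizat and Bach \cite{cb} answered Q2 for initial distributions with sufficiently large support. Their theorem was extended in \cite{woj,np} and, most recently, by Petit, Poon and Peyr\'e \cite{ppp}. All these results assume that the flow, or its velocity field, converges. Question Q3 has a positive answer if Brownian noise and a confining penalty are added \cite{mmn,hu,nws,chizat22}. For the unmodified flow, the known results are local \cite{cccf} or rely on special structure of the data or the model, such as a linear activation \cite{zp}. Closest to our setting, Chen, Vanden-Eijnden and Bruna \cite{cvb} prove exponential convergence on a finite training set with sufficiently large frozen output weights. They require linearly independent inputs, so that the number of samples is at most the dimension. Progress on Q1 for unbounded times is tied to Q3. Indeed, the time-uniform fluctuation bounds of \cite{crbv,gb} assume that the loss along the flow decays sufficiently fast.

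In this work, we answer Q3 for finite training sets with generic labels and for sigmoids with power-law tails. The number of samples and the dimension are arbitrary, both layers are trained, and the initial weights may be Gaussian with arbitrarily small variance. We show that the flow converges exponentially fast to a global minimizer (Theorem \ref{thm:mf}). We then show that the algorithm of \cite{hw}, run forever, interpolates the data and follows the flow uniformly in time, outside an event whose probability is exponentially small in the width (Theorem \ref{thm:sgd}). We are not aware of an earlier unconditional convergence theorem for this flow that allows such initializations and arbitrarily many samples in a fixed dimension.

The difficulty is that the weights are not known to be bounded. Output weights of opposite signs may diverge while their contributions cancel. The residual, that is, the vector of prediction errors, can then move far while the loss hardly decreases, and the usual {\L}ojasiewicz argument does not apply. The method of \cite{cb,ppp} constructs an \emph{escape region}, a set of neurons whose output weights grow forever if the residual stays close to a nonzero vector. A single excursion of the residual can empty such a region.

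Our proof tolerates the excursions. First, we show that if training is too slow, then the direction of the residual converges along a set of times of density one. To this end, Carath\'eodory's theorem replaces the infinitely wide network by finitely many neurons, and we adapt the Sard theorem for asymptotic critical values of Kurdyka, Orro and Simon \cite{kos}. Such o-minimal tools were applied to networks of finite width in \cite{jt,sad}. Second, we construct an escape region for which this weak form of convergence suffices. It consists of saturated neurons that move to infinity on a self-similar scale and react only to time averages of the residual. Data points with vanishing limiting residual still exert unbounded forces on these neurons. We show that in a scaling limit such forces act only as linear constraints, and linear constraints cannot stop radial motion.

The result has limitations. Our escape region uses the power-law tails, so that tanh, the logistic function and ReLU are not covered. Input distributions with infinite support are not covered either. We do not know whether the exceptional labels can be admitted, and the proof gives no explicit value for the rate.

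Section \ref{sec:mod} contains the model and the main results. In Section \ref{sec:overview}, we state the key lemmas and deduce the theorems from them. The lemmas on the flow are proved in Section \ref{sec:mf}, and those on SGD in Section \ref{sec:sgd}.

\section{Model and main results}\label{sec:mod}

We use the model of \cite{hw} with a finitely supported data distribution.

\subsection{Network architecture}
Fix $m\ge1$ distinct inputs $z_i=(x_i,1)\in\R^{d'}$, where the last coordinate provides the bias of the hidden neurons. Input $i$ has label $y_i\in\R$ and sampling probability $\pi_i>0$. We equip $\R^m$ with the inner product $\langle q,q'\rangle:=\sum_i\pi_iq_iq_i'$ and its norm $\|\cdot\|$. All other norms are Euclidean and are denoted by $|\cdot|$.

A neuron is a point $\theta=(c,w)\in\R\times\R^{d'}=:\R^d$. Given an activation function $\s$, a network with weight distribution $\mu$ produces the outputs
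$$F(\mu):=\int c\,\phi(w)\,\mu({\rm d}\theta)\in\R^m,\qquad \phi(w):=\big(\s(z_i^\top w)\big)_{i\le m},$$
and has loss $\frac12\|y-F(\mu)\|^2$.

\subsection{Stochastic gradient descent}
Let $A_i(c,w):=\big(\s(z_i^\top w),\,c\,\s'(z_i^\top w)z_i\big)$ be the gradient of $c\,\s(z_i^\top w)$. The initial weights $(\theta_0^{j,n})_{j\le n}$ are i.i.d.\ with law $\nu$. Independently of them, the indices $I_1,I_2,\dots$ are i.i.d.\ with law $\pi$. For all $k\ge0$, SGD performs the update
\begin{equation}\label{eq:sgd}
\theta^{j,n}_{(k+1)/n}:=\theta^{j,n}_{k/n}+\frac1n\,r^n_{k/n,I_{k+1}}\,A_{I_{k+1}}(\theta^{j,n}_{k/n}),\qquad r^n_t:=y-F\Big(\frac1n\sum_{j\le n}\delta_{\theta_t^{j,n}}\Big).
\end{equation}
Here, $\theta^{j,n}_t:=\theta^{j,n}_{\lfloor nt\rfloor/n}$, and $r^n_{t,i}$ is the $i$th entry of the residual $r_t^n$. For $q\in\R^m$, set
$$g_q(w):=\langle q,\phi(w)\rangle,\qquad V_q(c,w):=\sum_{i\le m}\pi_iq_iA_i(c,w)=\big(g_q(w),\,c\nabla g_q(w)\big).$$
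The \emph{mean-field flow} consists of maps $\Theta_t\colon\R^d\to\R^d$ and a continuous residual $(r_t)_{t\ge0}$ such that
\begin{equation}\label{eq:mf}
\partial_t\Theta_t=V_{r_t}(\Theta_t),\qquad\Theta_0={\rm id},\qquad r_t=y-F(\mu_t),\qquad\mu_t:=(\Theta_t)_*\nu.
\end{equation}
The curve $(\mu_t)_t$ is the Wasserstein gradient flow of the loss. The following assumptions are in force throughout.
\begin{enumerate}[leftmargin=2cm]
\item[\textbf{(CONT)}] The function $\s$ is bounded and differentiable, and $\s'$ is bounded and Lipschitz.
\item[\textbf{(SIGM)}] There are $\kappa,k_\s>0$ such that $|u|^{1+\kappa}\s'(u)\to k_\s$ as $|u|\to\infty$. The limits $\s_\pm:=\s(\pm\infty)$ satisfy $\s_-<\s_+$.
\item[\textbf{(TAME)}] The function $\s$ is globally subanalytic, i.e., definable in the o-minimal structure $\R_{\rm an}$.
\item[\textbf{(INIT)}] We have $\int(e^{ac^2}+|w|^2)\dd\nu<\infty$ for some $a>0$. There is $C_\nu>0$ such that $\nu([-C_\nu,C_\nu]\times U)>0$ for every nonempty open set $U\subseteq\R^{d'}$.
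\end{enumerate}

\begin{remark}
The structure $\R_{\rm an}$ is generated by the semialgebraic sets and the restrictions of analytic functions to compact cubes \cite{vdm}. The first three assumptions hold for $\arctan u$, for the softsign function $u/(1+|u|)$ and for $u/\sqrt{1+u^2}$. Assumption \textbf{(INIT)} holds for every nondegenerate Gaussian distribution. It also holds if $w$ is a nondegenerate Gaussian and $c$ is bounded, for instance $c=0$.
\end{remark}

Our main result is the following.

\begin{theorem}[Global convergence of the mean-field flow]\label{thm:mf}
There is a closed Lebesgue null set $\EE\subseteq\R^m$, depending only on $\s$ and $(z_i,\pi_i)_{i\le m}$, with the following property. For every $y\notin\EE$ and every $\nu$ satisfying \textup{\textbf{(INIT)}}, there are $C,\lambda>0$ and a map $\Theta_\infty\colon\R^d\to\R^d$ such that
$$\|r_t\|\le\|r_0\|e^{-\lambda t}\qquad\text{and}\qquad|\Theta_t(c,w)-\Theta_\infty(c,w)|\le C(1+|c|)e^{-\lambda t}$$
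for all $t\ge0$ and $(c,w)\in\R^d$. In particular, $\mu_t$ converges exponentially fast in the $2$-Wasserstein distance to a measure with zero loss.
\end{theorem}

The set $\EE$ is a finite union of submanifolds of dimension at most $m-1$. Thus, the theorem applies almost surely if the labels carry an arbitrarily small noise with a density. It also applies to the population risk when the inputs take finitely many values, as on the Boolean cube. In that case $y$ is the regression function, and the flow reaches the Bayes risk whenever $y\notin\EE$.

Next, we turn to networks of finite width.

\begin{theorem}[Global convergence of SGD]\label{thm:sgd}
Let $y\notin\EE$. There are $C,\lambda>0$ and, for each $\e>0$, a number $\beta>0$ such that for all large $n$ the following statements hold with probability at least $1-e^{-\beta n}$.
\begin{enumerate}
\item[(i)] We have $\|r_t^n\|\le Ce^{-\lambda t/2}$ for all $t\ge0$, and all weights converge as $t\to\infty$.
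\item[(ii)] We have $\sup_{t\ge0}\|r_t^n-r_t\|\le\e$ and $\frac1n\sum_{j\le n}\big(1\wedge\sup_{t\ge0}|\theta_t^{j,n}-\Theta_t(\theta_0^{j,n})|\big)\le\e$.
\end{enumerate}
\end{theorem}

The initial distributions in \cite{hw} have compact support. Sufficiently large compact supports are also allowed here.

\begin{corollary}[Truncated initialization]\label{cor:trunc}
Let $y\notin\EE$. If $R$ is large enough and the initial weights are drawn from $\nu$ conditioned on $\{|\theta|\le R\}$, then statement \textup{(i)} holds with probability at least $1-e^{-\beta n}$ for some $\beta>0$ and all large $n$.
\end{corollary}

\section{Proof overview}\label{sec:overview}

The letter $C$ denotes constants that may change from line to line. We introduce the accumulated residuals
$$\tau_t:=\int_0^t\|r_u\|\dd u,\qquad\tau^n_t:=\int_0^t\|r^n_u\|\dd u.$$
Since $\s$ and $\s'$ are bounded, there is a constant $C_0$, depending only on $\s$ and $(z_i,\pi_i)_i$, such that every neuron in \eqref{eq:mf} satisfies
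\begin{equation}\label{eq:move}
|c_t-c_0|\le C_0\tau_t,\qquad|w_t-w_0|\le C_0\tau_t(|c_0|+\tau_t).
\end{equation}
The same bounds hold for \eqref{eq:sgd} with $\tau_t^n$ in place of $\tau_t$.

\subsection{Proof of Theorem \ref{thm:mf} -- Mean-field flow}
The main task is to show that $\tau_\infty<\infty$. The argument has three steps.
\begin{enumerate}
\item[1.] If $\tau_\infty=\infty$, then the weights are $o(\sqrt{\tau_t})$ in mean square, and the direction of the residual converges in the mean.
\item[2.] This convergence forces a positive fraction of the weights to grow linearly in $\tau_t$, which is a contradiction.
\item[3.] Once $\tau_\infty<\infty$ is known, the saturated neurons yield an exponential rate.
\end{enumerate}
We start from the following standard fact, see also \cite{ppp}.

\begin{lemma}[Well-posedness and dissipation]\label{lem:wp}
Equation \eqref{eq:mf} has a unique solution on every interval $[0,T]$, and
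\begin{equation}\label{eq:diss}
\frac{\rm d}{{\rm d}t}\,\frac12\|r_t\|^2=-\int|V_{r_t}|^2\dd\mu_t.
\end{equation}
\end{lemma}

\subsubsection{Asymptotic critical points}
Let $\mathbb S$ be the unit sphere of $(\R^m,\|\cdot\|)$, and set $\psi_q(w):=|g_q(w)|+|w|\,|\nabla g_q(w)|$. We define $\Lambda$ as the set of all $(f,q)\in\R^m\times\mathbb S$ such that for every $\e>0$ there are $\tilde q\in\mathbb S$ and $(a_j,w_j)\in\R^d$, $j\le m+2$, with
\begin{equation}\label{eq:Lambda}
\Big\|\sum_ja_j\phi(w_j)-f\Big\|+\|\tilde q-q\|+\sum_j|a_j|\,\psi_{\tilde q}(w_j)<\e.
\end{equation}
Loosely speaking, $f$ is the output and $q$ is the direction of the residual at a critical point, which may lie at infinity. The set $\Lambda$ depends neither on $y$ nor on $\nu$.

\begin{lemma}[One critical direction per level]\label{lem:sard}
There is a closed set $\EE\subseteq\R^m$, which is a finite union of submanifolds of dimension less than $m$, such that for every $y\notin\EE$ and every $\ell\ge0$ at most one $q\in\mathbb S$ satisfies $(y-\ell q,q)\in\Lambda$.
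\end{lemma}

Suppose that $\tau_\infty=\infty$. Since $\|r_t\|$ is nonincreasing, it never vanishes, and we can use $s=\tau_t$ as a new time variable. For $\theta\sim\nu$, we put $q_s:=r_t/\|r_t\|$ and $\vartheta_s:=\Theta_t(\theta)$. Then
\begin{equation}\label{eq:ode}
\partial_s\vartheta_s=V_{q_s}(\vartheta_s),\qquad s\ge0.
\end{equation}

\begin{lemma}[Convergence in the mean]\label{lem:mean}
If $y\notin\EE$ and $\tau_\infty=\infty$, then $\E[|\vartheta_s|^2]=o(s)$ as $s\to\infty$, and there is $q\in\mathbb S$ such that
\begin{equation}\label{eq:mean}
\lim_{T\to\infty}\frac1T\int_0^T\|q_s-q\|\dd s=0.
\end{equation}
\end{lemma}

\subsubsection{Escape region}
The next lemma concerns a single neuron that is driven by an arbitrary path.

\begin{lemma}[Robust escape region]\label{lem:escape}
Let $(q_s)_{s\ge0}$ be a continuous path in $\mathbb S$ that satisfies \eqref{eq:mean} for some $q\in\mathbb S$. Then there are $G_*>0$ and a nonempty open set $U\subseteq\R^{d'}$ such that every solution $(c_s,w_s)_s$ of \eqref{eq:ode} starting in $[-C_\nu,C_\nu]\times U$ satisfies $|c_s|/s\to G_*$.
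\end{lemma}

\subsubsection{Exponential rate}
The last ingredient says that the features cannot degenerate while the accumulated residual stays bounded.

\begin{lemma}[Coercivity]\label{lem:coerc}
For every $\bar\tau<\infty$, there are $\lambda\in(0,1]$ and a weakly open neighborhood $\NN$ of $\nu$ with the following property. If $\nu'\in\NN$ and a measurable map $W\colon\R^d\to\R^{d'}$ satisfies $|W(c,w)-w|\le C_0\bar\tau(|c|+\bar\tau)$, then
$$\int g_q(W)^2\dd\nu'\ge\lambda\|q\|^2\qquad\text{for all }q\in\R^m.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:mf}]
Take $\EE$ from Lemma \ref{lem:sard} and let $y\notin\EE$. Suppose that $\tau_\infty=\infty$. By Lemmas \ref{lem:mean} and \ref{lem:escape}, Fatou's lemma and \textbf{(INIT)},
$$\liminf_{s\to\infty}s^{-2}\,\E[|\vartheta_s|^2]\ge G_*^2\,\nu([-C_\nu,C_\nu]\times U)>0.$$
This contradicts $\E[|\vartheta_s|^2]=o(s)$. Hence $\tau_\infty<\infty$.

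Now, apply Lemma \ref{lem:coerc} with $\bar\tau:=\tau_\infty+2$, with $\nu'=\nu$ and with $W$ the $w$-component of $\Theta_t$. This is allowed by \eqref{eq:move}. Since $|V_q|\ge|g_q|$, the right side of \eqref{eq:diss} is at most $-\lambda\|r_t\|^2$, and so $\|r_t\|\le\|r_0\|e^{-\lambda t}$. Finally, \eqref{eq:move} gives $|\partial_t\Theta_t(c,w)|\le C(1+|c|)\|r_t\|$. Integrating over $[t,\infty)$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sgd} -- Stochastic gradient descent}
We follow the flow until the residual is small and then use a local supermartingale argument, in the spirit of \cite{os}. Let $\nu^n$ be the empirical measure of the initial weights. We write $\Theta^n_t(\theta)$ for the result of applying the updates in \eqref{eq:sgd}, with the realized residuals and indices, to an arbitrary starting point $\theta$. Thus, $\theta^{j,n}_t=\Theta_t^n(\theta_0^{j,n})$. The first lemma is a deterministic form of the law of large numbers from \cite{mmn,siri}.

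\begin{lemma}[Bounded time intervals]\label{lem:finite}
For all $B,T,\e>0$, there are $\delta>0$ and a weakly open neighborhood $\NN'$ of $\nu$ such that, whenever $n\ge1/\delta$ and
\begin{equation}\label{eq:good}
\nu^n\in\NN',\qquad\int c^2\dd\nu^n\le B,\qquad\max_{i\le m}\max_{k\le nT}\big|\#\{l\le k\colon I_l=i\}-k\pi_i\big|\le\delta n,
\end{equation}
both inequalities of Theorem \ref{thm:sgd}\,\textup{(ii)} hold with the suprema restricted to $t\le T$.
\end{lemma}

\begin{lemma}[One step of SGD]\label{lem:step}
For all $B,\bar\tau>0$, there is $C_1\ge1$ with the following property. Suppose that $\int c^2\dd\nu^n\le B$, $\tau^n_{k/n}\le\bar\tau$ and $r:=r^n_{k/n}\ne0$. Then
$$\xi_{k+1}:=\frac1{n\|r\|^2}\sum_{j\le n}r_{I_{k+1}}\,A_{I_{k+1}}(\theta^{j,n}_{k/n})^\top V_r(\theta^{j,n}_{k/n})$$
satisfies $|\xi_{k+1}|\le C_1$ and $\|r^n_{(k+1)/n}\|\le\|r\|\exp(-\xi_{k+1}/n+C_1n^{-3/2})$.
\end{lemma}

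\begin{proof}[Proof of Theorem \ref{thm:sgd}]
Let $\bar\tau=\tau_\infty+2$, and take $\lambda$ and $\NN$ from Lemma \ref{lem:coerc}, as in the proof of Theorem \ref{thm:mf}. Set $B:=1+\int c^2\dd\nu$ and $\rho:=1+\|r_0\|$. Let $T$ be an integer so large that $(T+10\rho/\lambda)e^{-\lambda T}\le1$. We apply Lemma \ref{lem:finite} with accuracy $e^{-\lambda T}$, and let $\Omega_1$ be the event that $\nu^n\in\NN$ and \eqref{eq:good} holds. By the theorems of Sanov and Cram\'er and by Hoeffding's inequality, $\P(\Omega_1^c)$ is exponentially small in $n$. On $\Omega_1$,
\begin{equation}\label{eq:early}
\|r^n_t\|\le\rho e^{-\lambda t}\quad\text{for }t\le T,\qquad\text{and}\qquad\tau^n_T\le\tau_\infty+1.
\end{equation}

Let $\FF_k$ be generated by the initial weights and $I_1,\dots,I_k$. Then $\Omega_1\in\FF_{nT}$, and $k_*:=\inf\{k\ge nT\colon\tau^n_{k/n}>\bar\tau\}$ is a stopping time. For $k\ge nT$, define $\xi_{k+1}$ as in Lemma \ref{lem:step} if $\Omega_1$ occurs, $k<k_*$ and $r=r^n_{k/n}\ne0$. Otherwise, set $\xi_{k+1}:=\lambda$. In the first case, \eqref{eq:move} and Lemma \ref{lem:coerc} give
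$$\E[\xi_{k+1}\mid\FF_k]=\|r\|^{-2}\int|V_r(\Theta^n_{k/n})|^2\dd\nu^n\ge\lambda.$$
By Hoeffding's lemma, $\exp\big(h\sum_{nT<l\le k}(3\lambda/4-\xi_l)\big)$ is therefore a supermartingale for $h:=\lambda/(2C_1^2)$. By the maximal inequality, the event
$$\Omega_2:=\Big\{\sum_{nT<l\le k}\xi_l\ge\frac{3\lambda}4(k-nT)-n\ \text{ for all }k\ge nT\Big\}$$
has probability at least $1-e^{-hn}$.

Let $n$ be so large that $C_1n^{-1/2}\le\lambda/4$, and note that a vanishing residual stays zero. On $\Omega_1\cap\Omega_2$, iterating Lemma \ref{lem:step} gives
\begin{equation}\label{eq:late}
\|r^n_t\|\le e\,\|r_T^n\|\,e^{-\lambda(\lfloor nt\rfloor/n-T)/2}\le5\rho\,e^{-\lambda(T+t)/2}\qquad\text{for }T\le t\le k_*/n.
\end{equation}
The right side has integral $10\rho e^{-\lambda T}/\lambda\le1$ over $[T,\infty)$. By \eqref{eq:early}, a finite $k_*$ would thus satisfy $\tau^n_{k_*/n}\le\bar\tau$, contrary to its definition. Hence $k_*=\infty$, and the bound in (i) holds with $C=5\rho$.

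By \eqref{eq:move} and \eqref{eq:late}, the path of neuron $j$ after time $T$ has length at most $C(1+|c_0^{j,n}|)e^{-\lambda T}$, where $C$ does not depend on $T$. In particular, the weights converge. The same length bound holds for $\Theta_t(\theta_0^{j,n})$. Together with Lemma \ref{lem:finite}, this bounds both quantities in (ii) by $C(1+\sqrt B)e^{-\lambda T}$, which is less than $\e$ if $T$ was chosen large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trunc}]
The preceding proof uses the law of the initial weights only to show that $\nu^n\in\NN\cap\NN'$ and $\int c^2\dd\nu^n\le B$ outside an exponentially unlikely event. For large $R$, the conditioned law lies in the open set $\NN\cap\NN'$ and gives $c^2$ a mean less than $B$. So the theorems of Sanov and Cram\'er apply again.
\end{proof}

\section{Proofs for Theorem \ref{thm:mf} -- mean-field flow}\label{sec:mf}

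\subsection{Proofs -- well-posedness}

\begin{proof}[Proof of Lemma \ref{lem:wp}]
For a continuous path $a\colon[0,T]\to\R^m$, let $\Theta^a$ be the flow of $\dot\theta_t=V_{a_t}(\theta_t)$. It exists on $[0,T]$ by the analog of \eqref{eq:move}. Solutions of \eqref{eq:mf} correspond to fixed points of the map $\Psi(a)_t:=y-F((\Theta_t^a)_*\nu)$. The time derivative of $c_t\phi(w_t)$ is bounded by $C(1+c_0^2)$. Hence we may differentiate under the integral, and every fixed point satisfies \eqref{eq:diss}. In particular, it is bounded by $\|r_0\|$.

Let $a$ and $a'$ be bounded by $\|r_0\|+1$. The trajectories starting at $(c,w)$ stay in a strip $\{|c'|\le|c|+C\}$, on which the vector fields have Lipschitz constant $C(1+|c|)$. Gronwall's lemma gives
$$|\Theta_t^a(c,w)-\Theta_t^{a'}(c,w)|\le Ce^{C|c|}\int_0^t\|a_u-a_u'\|\dd u.$$
By \textbf{(INIT)}, it follows that $\|\Psi(a)_t-\Psi(a')_t\|\le C\int_0^t\|a_u-a'_u\|\dd u$. By Picard iteration, the composition of $\Psi$ with the projection onto the ball of radius $\|r_0\|+1$ has a unique fixed point. Identity \eqref{eq:diss} holds until this fixed point reaches the boundary of the ball, and so it never does.
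\end{proof}

\subsection{Proofs -- asymptotic critical points}
In this subsection, \emph{definable} means definable in $\R_{\rm an}$. We use the following facts, which can be found in \cite{vdm}.
\begin{enumerate}[leftmargin=1.2cm]
\item[(O1)] Sets and maps described by first-order formulas in definable data are definable. This includes derivatives and, by \textbf{(TAME)}, the set $\Lambda$.
\item[(O2)] A definable family of nonempty sets has a definable selection.
\item[(O3)] Given finitely many definable sets and maps, there is a finite decomposition into $C^1$ cells that is compatible with the sets and on whose cells the maps are $C^1$. If a definable subset of $\R^m$ has empty interior, then its closure is a finite union of submanifolds of dimension less than $m$.
\item[(O4)] A definable function $h\colon(0,1)\to\R$ either vanishes near $0$ or satisfies $h(\e)\sim a\e^p$ as $\e\to0$, for some $a\ne0$ and $p\in\mathbb Q$.
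\end{enumerate}
The next estimate plays the role that Puiseux expansions with parameters play in \cite{kos}.

\begin{lemma}[Logarithmic derivatives]\label{lem:log}
Let $J$ be an open interval and let $h\colon J\times(0,1)\to\R$ be definable. For almost every $s\in J$, there is $C_s<\infty$ such that $\partial_sh(s,\e)$ exists and $|\partial_sh(s,\e)|\le C_s|h(s,\e)|$ for all small $\e$.
\end{lemma}

\begin{proof}
By (O3), all but finitely many points of $J$ have a neighborhood $[s_1,s_2]$ with the following property: on some rectangle $[s_1,s_2]\times(0,\e_0)$, the function $h$ is $C^1$, and each of $h$ and $\partial_sh$ has a constant sign. If $h$ vanishes there, we are done. Otherwise, (O4) gives
$$\int_{s_1}^{s_2}\Big|\frac{\partial_sh(s,\e)}{h(s,\e)}\Big|\dd s=\Big|\log\frac{h(s_2,\e)}{h(s_1,\e)}\Big|=O(\log(1/\e)).$$
By Fatou's lemma, for almost every $s$ the quotient $|\partial_sh/h|(s,\e)$ is $O(\log(1/\e))$ along a sequence $\e\to0$. For fixed $s$ this quotient is definable in $\e$. By (O4), it is therefore bounded as $\e\to0$.
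\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sard}]
First, we show that every definable $C^1$ curve $(f(s),q(s))_{s\in J}$ in $\Lambda$ satisfies
\begin{equation}\label{eq:leg}
\langle q(s),f'(s)\rangle=0.
\end{equation}
By (O2), we can choose $a_j$, $w_j$ and $\tilde q$ in \eqref{eq:Lambda} as definable functions of $(s,\e)$. Put $b:=\sum_ja_j\phi(w_j)-f$. Apply Lemma \ref{lem:log} to each $a_j$ and to all coordinates of $w_j$ and $b$. For almost every $s$ and all small $\e$, the chain rule gives
$$|\langle\tilde q,f'(s)\rangle|=\Big|\sum_j\big(g_{\tilde q}(w_j)\,\partial_sa_j+a_j\nabla g_{\tilde q}(w_j)^\top\partial_sw_j\big)-\langle\tilde q,\partial_sb\rangle\Big|\le C_s\Big(\sum_j|a_j|\psi_{\tilde q}(w_j)+\|b\|\Big)\le C_s\e.$$
Letting $\e\to0$ proves \eqref{eq:leg} for almost every $s$, and by continuity for every $s$.

Now, let $\EE_0$ be the definable set of all $y$ for which there are $\ell\ge0$ and $q^1\ne q^2$ with $(y-\ell q^1,q^1)\in\Lambda$ and $(y-\ell q^2,q^2)\in\Lambda$. Suppose that $\EE_0$ has an interior point. By (O2) and (O3), we can choose $\ell$, $q^1$ and $q^2$ as definable $C^1$ functions of $y$ on an open ball. Let $q\in\{q^1,q^2\}$ and $v\in\R^m$. Applying \eqref{eq:leg} along the line $y+sv$ and using $\|q\|=1$, we obtain
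$$0=\langle q,\,v-(\partial_v\ell)q-\ell\,\partial_vq\rangle=\langle q,v\rangle-\partial_v\ell.$$
Thus, both $q^1$ and $q^2$ equal the gradient of $\ell$, which is a contradiction. By (O3), the closure $\EE$ of $\EE_0$ has the asserted properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mean}]
For $s=\tau_t$, write $\ell_s:=\|r_t\|$, $D_s:=\E[|V_{q_s}(\vartheta_s)|^2]$ and $R_s:=\E[|\vartheta_s|^2]^{1/2}$. In the new time variable, \eqref{eq:diss} reads $\partial_s\ell_s=-D_s$. Hence $\ell_s$ decreases to some $\ell\ge0$, and $\int_0^\infty D_s\dd s\le\ell_0$. By \eqref{eq:ode} and the Cauchy--Schwarz inequality,
$$R_s\le R_{s_0}+\sqrt s\,\Big(\int_{s_0}^\infty D_u\dd u\Big)^{1/2}\qquad\text{for }s\ge s_0.$$
Since $s_0$ is arbitrary, $R_s=o(\sqrt s)$. Writing $\vartheta_s=(c_s,w_s)$, we measure the failure of criticality by
$$\Delta_s:=\E\big[|c_s|\psi_{q_s}(w_s)\big]\le\E\big[|\vartheta_s|\,|V_{q_s}(\vartheta_s)|\big]\le R_s\sqrt{D_s}.$$
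Then
\begin{equation}\label{eq:defect}
\frac1T\int_0^T\Delta_s\dd s\le\sqrt{\ell_0/T}\,\sup_{s\le T}R_s\overset{T\to\infty}\longrightarrow0.
\end{equation}

The vector $(y-\ell_sq_s,\Delta_s)\in\R^{m+1}$ is the mean of $(c_s\phi(w_s),|c_s|\psi_{q_s}(w_s))$. The mean of an integrable random vector lies in the convex hull of its range. By Carath\'eodory's theorem, after absorbing the convex coefficients into the output weights, there are therefore $(a_j,w_j)_{j\le m+2}$ with
$$y-\ell_sq_s=\sum_ja_j\phi(w_j),\qquad\Delta_s=\sum_j|a_j|\psi_{q_s}(w_j).$$
Consequently, if $s_l\to\infty$, $\Delta_{s_l}\to0$ and $q_{s_l}\to q$, then $(y-\ell q,q)\in\Lambda$. Such a sequence exists by \eqref{eq:defect}, and by Lemma \ref{lem:sard} all such sequences have the same limit $q$. Since $\mathbb S$ is compact, for every $\e>0$ there is thus $\delta>0$ such that $s\ge1/\delta$ and $\Delta_s\le\delta$ imply $\|q_s-q\|\le\e$. Hence $\|q_s-q\|\le\e+2\Delta_s/\delta$ for all $s\ge1/\delta$, and \eqref{eq:mean} follows from \eqref{eq:defect}.
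\end{proof}

\subsection{Proofs -- escape region}\label{sec:escape}
Fix $q\in\mathbb S$ and let $S:=\{i\colon q_i\ne0\}$. The hyperplanes $\{z_i^\top w=0\}$, $i\in S$, divide $\R^{d'}$ into open convex cones, which we call \emph{chambers}. The function
$$G_q(w):=\lim_{N\to\infty}g_q(Nw)$$
is constant on each chamber. The hyperplanes are distinct, and crossing only the $i$th one changes $G_q$ by $\pm(\s_+-\s_-)\pi_iq_i\ne0$. Hence $G_q$ is nonzero on some chamber.

Let $\CC$ be a chamber on which $G_q$ takes its largest value $G_*$ among all chambers. For $i\in S$, let $\chi_i\in\{\pm1\}$ be the sign of $z_i^\top w$ on $\CC$, and put
$$\gamma_i(w):=\chi_iz_i^\top w,\qquad\gamma(w):=\min_{i\in S}\gamma_i(w),\qquad p_i:=\chi_i\pi_iq_i.$$
Far out in $\CC$, the leading term of $G_*-g_q$ is the potential
\begin{equation}\label{eq:P}
P(w):=\frac{k_\s}\kappa\sum_{i\in S}p_i\gamma_i(w)^{-\kappa},\qquad\text{with}\qquad\nabla P(w)=-k_\s\sum_{i\in S}\pi_iq_i|z_i^\top w|^{-1-\kappa}z_i.
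\end{equation}
Some of the $p_i$ may be negative. Nevertheless, thanks to the bias coordinate, $P$ is positive and blows up at the boundary of $\CC$.

\begin{lemma}[Repelling walls]\label{lem:wall}
There is $\e_0>0$ such that $P(w)\ge\e_0\gamma(w)^{-\kappa}$ for all $w\in\CC$.
\end{lemma}

\begin{proof}
Write $p(I):=\sum_{i\in I}p_i$. If $w'$ lies in any chamber, then the maximality of $G_*$ gives
\begin{equation}\label{eq:max}
p(\{i\in S\colon\gamma_i(w')<0\})=\frac{G_*-G_q(w')}{\s_+-\s_-}\ge0.
\end{equation}
Let $\mathbf e:=(0,\dots,0,1)$, so that $\gamma_i(\mathbf e)=\chi_i$. For $w\in\CC$, $\chi\in\{\pm1\}$ and $u>0$, set $I_u^\chi(w):=\{i\in S\colon\chi_i=\chi,\ \gamma_i(w)<u\}$. Applying \eqref{eq:max} to $w-u\chi\mathbf e$ shows that $p(I_u^\chi(w))\ge0$ for all but finitely many $u$. Moreover,
\begin{equation}\label{eq:layer}
P(w)=k_\s\sum_{\chi=\pm1}\int_0^\infty p(I^\chi_u(w))\,u^{-1-\kappa}\dd u.
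\end{equation}

If the lemma is false, then by homogeneity there are $w_l\in\CC$ with $\gamma(w_l)=1$ and $P(w_l)\to0$. Along a subsequence, $\gamma_i(w_l)\to\bar\gamma_i\in[1,\infty]$ for every $i\in S$. Choose $\chi$ such that $I:=\{i\in S\colon\chi_i=\chi,\ \bar\gamma_i=1\}$ is nonempty. Choose $\zeta\in(0,1)$ such that $\bar\gamma_i>1+2\zeta$ for all other $i\in S$ with $\chi_i=\chi$.

Pick $i_0\in I$ such that $x_{i_0}$ is a vertex of the convex hull of $\{x_i\colon i\in I\}$. Separating it from the other points by an affine function, we find $h\in\R^{d'}$ with $\gamma_{i_0}(h)<0$, with $\gamma_i(h)>0$ for $i\in I\setminus\{i_0\}$, and with $|\gamma_i(h)|\le\zeta$ for all $i\in S$. For large $l$, both points $w_l-\chi\mathbf e\pm h$ lie in chambers. The corresponding index sets in \eqref{eq:max} are $\{i_0\}$ and $I\setminus\{i_0\}$. As $p_{i_0}\ne0$, we conclude that $p(I)\ge p_{i_0}>0$. But $I_u^\chi(w_l)=I$ for all $u\in[1+\zeta,1+2\zeta]$ and all large $l$. By \eqref{eq:layer}, $P(w_l)$ is then bounded away from zero, which is a contradiction.
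\end{proof}

A data point $i\notin S$ acts strongly on a distant neuron only in a slab around the hyperplane $\{z_i^\top w=0\}$. The next lemma shows that such forces produce little displacement, however large they are. It is closely related to the perceptron cycling theorem \cite{bl} and to the estimates for the Skorokhod problem with normal reflection in \cite{di}. We give a direct proof.

\begin{lemma}[Forces confined to slabs]\label{lem:slab}
There is a constant $C_*$, depending only on $(z_i)_i$, with the following property. Let $\delta>0$, let $w\colon[t_0,t_1]\to\R^{d'}$ be absolutely continuous, and let $v\colon[t_0,t_1]\to\R^{d'}$ be integrable. If
$$\dot w(t)-v(t)\in\operatorname{span}\{z_i\colon|z_i^\top w(t)|\le\delta\}\qquad\text{for almost every }t,$$
then $|w(t_1)-w(t_0)|\le C_*\big(\delta+\int_{t_0}^{t_1}|v|\dd t\big)$.
\end{lemma}

\begin{proof}
We first construct a function that is insensitive to these forces. Let $\mathcal L$ be the finite family of subspaces spanned by subsets of $\{z_1,\dots,z_m\}$, including $\{0\}$. Let $\Pi_E$ denote the orthogonal projection onto $E\in\mathcal L$. By equivalence of norms, there is $\Gamma$ such that
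$$|\Pi_{E+\R z_i}u|^2\le\Gamma\big(|\Pi_Eu|^2+(z_i^\top u)^2\big)\qquad\text{for all }E\in\mathcal L,\ i\le m,\ u\in\R^{d'}.$$
Set $b_0:=1$ and $b_{k+1}:=b_k+\Gamma(b_k+1)+1$, and define
$$N_E(u):=\big(|u|^2-|\Pi_Eu|^2+b_{\dim E}\big)^{1/2},\qquad N(u):=\max_{E\in\mathcal L}N_E(u)\ge|u|.$$
We claim that if $E$ attains the maximum at $u$, then $E$ contains every $z_i$ with $|z_i^\top u|\le1$. Indeed, let $k:=\dim E$. From $N_E(u)\ge|u|$ we get $|\Pi_Eu|^2\le b_k$. If such a $z_i$ were not in $E$, then
$$N_{E+\R z_i}(u)^2\ge|u|^2-\Gamma(b_k+1)+b_{k+1}>|u|^2+b_k\ge N_E(u)^2,$$
contrary to maximality.

Now, suppose that $u(t)$ is absolutely continuous and that $\dot u-\tilde v\in\operatorname{span}\{z_i\colon|z_i^\top u|\le1\}$ almost everywhere. Consider a time at which $u$ and $N(u)$ are differentiable, and let $E$ attain the maximum. The function $N(u)-N_E(u)$ has a minimum at this time, so the two derivatives agree. The gradient of $N_E$ is orthogonal to $E$ and has norm at most $1$. By the claim,
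\begin{equation}\label{eq:N}
\frac{\rm d}{{\rm d}t}N(u(t))\le|\tilde v(t)|\qquad\text{for almost every }t.
\end{equation}

To prove the lemma, set $L:=2N(0)+2$, $K:=1+L\max_i|z_i|$ and $\eta:=\delta+\int_{t_0}^{t_1}|v|\dd t$. By the pigeonhole principle, there is $\varrho\in\{\eta,K\eta,\dots,K^m\eta\}$ such that none of the $m$ numbers $|z_i^\top w(t_0)|$ lies in $(\varrho,K\varrho]$. As long as $|w(t)-w(t_0)|\le L\varrho$, the inequality $|z_i^\top w(t)|\le\delta$ forces $|z_i^\top w(t_0)|\le K\varrho$, and hence $|z_i^\top w(t_0)|\le\varrho$. During this time, \eqref{eq:N} thus applies to $u:=(w-w(t_0))/(2\varrho)$ and $\tilde v:=v/(2\varrho)$. It yields
$$|w(t)-w(t_0)|\le2\varrho N(0)+\eta<L\varrho.$$
So the distance $L\varrho$ is never reached, and we may take $C_*:=LK^m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:escape}]
Equation \eqref{eq:ode} is invariant under changing the signs of $q_s$ and $c_s$ simultaneously. Since $G_q$ is nonzero on some chamber, we may thus assume that $G_*>0$. Put $\alpha:=2/(2+\kappa)$, so that $2-\alpha=\alpha(1+\kappa)$. Fix a closed ball $\mathcal B\subseteq\CC$ of positive radius. We consider solutions with $|c_0|\le C_\nu$ and $w_0\in T_0^\alpha\mathcal B$, where $T_0\ge C_\nu$ is large. The set $U$ will be the interior of $T_0^\alpha\mathcal B$. All constants below are independent of $T_0$ and of the starting point.

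\smallskip
\emph{I. Upper bound.} Let $T\ge T_0$. For $s\le T$ we have $|c_s|\le CT$ and
$$\partial_sw_s=c_s\sum_{i\le m}\pi_iq_{s,i}\,\s'(z_i^\top w_s)z_i.$$
By \textbf{(CONT)} and \textbf{(SIGM)}, $|\s'(u)|\le C|u|^{-1-\kappa}$. The terms with $|z_i^\top w_s|>T^\alpha$ therefore have total norm at most $CT^{1-\alpha(1+\kappa)}=CT^{\alpha-1}$. Lemma \ref{lem:slab} with $\delta=T^\alpha$ gives a constant $R$ such that
\begin{equation}\label{eq:upper}
|w_s|\le RT^\alpha\qquad\text{whenever }T\ge s\vee T_0.
\end{equation}

\smallskip
\emph{II. A moving barrier.} Fix
\begin{equation}\label{eq:M}
M>\max\Big\{\max_{\mathcal B}P,\ \frac{8R^2}{3\kappa^2G_*}\Big\}.
\end{equation}
Let $s_*$ be the first time at which one of the conditions $w_s\in\CC$ and $P(w_s)<M(s\vee T_0)^{-\alpha\kappa}$ fails. Then $s_*>0$. With $\gamma_0:=(\e_0/M)^{1/\kappa}$, Lemma \ref{lem:wall} and continuity show that
\begin{equation}\label{eq:margin}
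\gamma(w_s)\ge\gamma_0(s\vee T_0)^\alpha\qquad\text{for all finite }s\le s_*.
\end{equation}
So if $s_*<\infty$, then $w_{s_*}\in\CC$ and $P(w_{s_*})=M(s_*\vee T_0)^{-\alpha\kappa}$. Since $|\s(\pm u)-\s_\pm|\le Cu^{-\kappa}$ for $u>0$, we also have
\begin{equation}\label{eq:c}
|\partial_sc_s-G_*|\le C\|q_s-q\|+C(s\vee T_0)^{-\alpha\kappa}\qquad\text{for all finite }s\le s_*.
\end{equation}
If $s_*=\infty$, then \eqref{eq:mean} and \eqref{eq:c} give $c_s/s\to G_*$. It thus remains to show that, for $T_0$ large enough, $s_*=\infty$ for all our starting points.

\smallskip
\emph{III. Scaling limit.} Suppose instead that there is a sequence $T_0\to\infty$ of values admitting a starting point with $s_*<\infty$. Along this sequence, set $T:=s_*\vee T_0$ and
$$\tilde c(t):=c_{Tt}/T,\qquad\tilde w(t):=w_{Tt}/T^\alpha,\qquad t\le s_*/T.$$
After passing to a subsequence, we are in one of two cases.
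\begin{enumerate}
\item[(a)] We always have $s_*<T_0$, and $s_*/T\to t_1\in[0,1]$. Then we put $t_0:=0$.
\item[(b)] We always have $s_*\ge T_0$, so that $s_*/T=1$. Then we put $t_0:=1/2$ and $t_1:=1$.
\end{enumerate}
In both cases $P(\tilde w(s_*/T))=M$. By \eqref{eq:upper} and \eqref{eq:margin}, on the interval $[t_0,s_*/T]$ the path $\tilde w$ stays in the compact set $\{|w|\le R,\ \gamma(w)\ge\gamma_0/2\}\subseteq\CC$. By \eqref{eq:mean} and \eqref{eq:c}, we have $\tilde c(t)-G_*t\to0$ uniformly. The rescaled equation is
$$\partial_t\tilde w=\tilde c\sum_{i\le m}\pi_iq_{Tt,i}\,\omega_T(z_i^\top\tilde w)z_i,\qquad\omega_T(u):=T^{\alpha(1+\kappa)}\s'(T^\alpha u).$$

Fix $\delta\in(0,\gamma_0/2)$, and let $v_\delta$ be the part of the right side that comes from the indices with $|z_i^\top\tilde w|>\delta$. These indices include all of $S$. By \textbf{(SIGM)}, $\omega_T(u)\to k_\s|u|^{-1-\kappa}$ uniformly on $\{|u|\ge\delta\}$. Hence \eqref{eq:mean} and \eqref{eq:P} imply that
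\begin{equation}\label{eq:drift}
\int_{t_0}^{s_*/T}\big|v_\delta(t)+G_*t\,\nabla P(\tilde w(t))\big|\dd t\longrightarrow0.
\end{equation}
By Lemma \ref{lem:slab},
$$|\tilde w(t)-\tilde w(t')|\le C_*\delta+C|t-t'|+o(1)$$
uniformly in $t,t'\in[t_0,s_*/T]$, where $C$ does not depend on $\delta$. We extend $\tilde w$ by a constant after time $s_*/T$. Since $\delta$ is arbitrary, these paths are equicontinuous on $[t_0,1]$, and a subsequence converges uniformly to a Lipschitz path $W$. It satisfies $|W|\le R$ and $P(W(t_1))=M$. In case (a), moreover, $W(0)\in\mathcal B$.

\smallskip
\emph{IV. Identification of the limit.} For $t\in(t_0,t_1)$, let $Q_t$ be the orthogonal projection onto $\{z_i\colon z_i^\top W(t)=0\}^\perp$. Fix such a $t$, and take $\delta\in(0,\gamma_0/2)$ smaller than half of every nonzero $|z_i^\top W(t)|$. In a fixed neighborhood of $t$ and for large $T$, only indices with $z_i^\top W(t)=0$ can satisfy $|z_i^\top\tilde w|\le\delta$. So $Q_t\,\partial_u\tilde w(u)=Q_tv_\delta(u)$ in this neighborhood, and \eqref{eq:drift} yields
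$$Q_t\big(W(t')-W(t)\big)=-\int_t^{t'}G_*u\,Q_t\nabla P(W(u))\dd u\qquad\text{for $t'$ close to $t$.}$$
The derivative of the Lipschitz function $z_i^\top W$ vanishes almost everywhere on its zero set. Hence $\dot W(t)=Q_t\dot W(t)$ for almost every $t$, and we arrive at
$$\dot W(t)=-G_*t\,Q_t\nabla P(W(t))\qquad\text{for almost every }t\in(t_0,t_1).$$

The constraints do not affect the radial direction, because $Q_tW(t)=W(t)$. Euler's identity thus gives $W^\top Q_t\nabla P(W)=-\kappa P(W)$, and so $|Q_t\nabla P(W)|\ge\kappa P(W)/R$. Therefore,
$$\frac{\rm d}{{\rm d}t}\,\frac1{P(W(t))}=G_*t\,\frac{|Q_t\nabla P(W(t))|^2}{P(W(t))^2}\ge\frac{\kappa^2G_*}{R^2}\,t\qquad\text{for almost every }t\in(t_0,t_1).$$
In case (a), it follows that $M=P(W(t_1))\le P(W(0))\le\max_{\mathcal B}P$. In case (b), integration over $[1/2,1]$ gives $1/M\ge3\kappa^2G_*/(8R^2)$. Both conclusions contradict \eqref{eq:M}.
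\end{proof}

\subsection{Proofs -- exponential rate}

\begin{proof}[Proof of Lemma \ref{lem:coerc}]
Set $\varrho:=1+C_0\bar\tau(C_\nu+1+\bar\tau)$ and let $q\in\mathbb S$. As noted in Section \ref{sec:escape}, there is a point $w$ in a chamber with $G_q(w)\ne0$. As $N\to\infty$, we have $g_q(Nw+h)\to G_q(w)$ uniformly in $|h|\le\varrho$. Since $\phi$ is bounded, there are thus $w_q\in\R^{d'}$, $\e_q>0$ and a neighborhood of $q$ such that $|g_{q'}(w_q+h)|\ge\e_q$ for all $q'$ in this neighborhood and all $|h|\le\varrho$. Finitely many such neighborhoods, belonging to $q^1,\dots,q^L$, cover $\mathbb S$.

By \textbf{(INIT)}, the open sets $O_l:=\{|c|<C_\nu+1,\ |w-w_{q^l}|<1\}$ have positive $\nu$-measure. By the portmanteau theorem, the set
$$\NN:=\{\nu'\colon\nu'(O_l)>\nu(O_l)/2\text{ for all }l\le L\}$$
is weakly open. On $O_l$ we have $|W-w_{q^l}|\le\varrho$. Hence the assertion holds with $\lambda:=1\wedge\min_l\e_{q^l}^2\nu(O_l)/2$.
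\end{proof}

\section{Proofs for Theorem \ref{thm:sgd} -- stochastic gradient descent}\label{sec:sgd}

It remains to prove Lemmas \ref{lem:finite} and \ref{lem:step}. Both statements are deterministic.

\begin{proof}[Proof of Lemma \ref{lem:finite}]
If the lemma fails, then there is a sequence of realizations that violate the conclusion and along which $n\to\infty$, $\nu^n\to\nu$ weakly, $\int c^2\dd\nu^n\le B$, and the maximum in \eqref{eq:good} is $o(n)$. By the last property, the indicator functions $h_i^n(u):=\mathbf 1\{I_{\lfloor nu\rfloor+1}=i\}$ converge weak-$*$ in $L^\infty([0,T])$ to $\pi_i$. The update equation reads
\begin{equation}\label{eq:euler}
\Theta_t^n(\theta)=\theta+\sum_{i\le m}\int_0^{\lfloor nt\rfloor/n}h_i^n(u)\,r^n_{u,i}\,A_i(\Theta^n_u(\theta))\dd u.
\end{equation}

By \eqref{eq:move}, we have $\|r_t^n\|\le C(1+\sqrt B+\tau_t^n)$. Gronwall's lemma then bounds $r^n$ on $[0,T]$, uniformly in $n$. One update therefore changes $\Theta^n(c,w)$ by at most $C(1+|c|)/n$, and it changes $r^n$ by at most $C(1+B)/n$. Along a subsequence, $r^n$ thus converges uniformly to a continuous path $a$.

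If $\theta^n\to\theta$, then the paths $(\Theta^n_t(\theta^n))_{t\le T}$ are likewise precompact in the uniform norm. By \eqref{eq:euler}, each limit solves $\dot\theta_t=V_{a_t}(\theta_t)$ with initial value $\theta$. Hence $\Theta^n$ converges, uniformly on compact subsets of $[0,T]\times\R^d$, to the flow $\Theta^a$ from the proof of Lemma \ref{lem:wp}. The output of the neuron $\Theta^n_t(c,w)$ is bounded by $C(1+|c|)$, which is uniformly integrable with respect to $(\nu^n)_n$. Passing to the limit in the definition of $r_t^n$ gives $a_t=y-F((\Theta_t^a)_*\nu)$. By Lemma \ref{lem:wp}, we have $a=r$ and $\Theta^a=\Theta$. Since $(\nu^n)_n$ is tight, both quantities in the conclusion tend to zero along the subsequence, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Write $\theta^j:=\theta_{k/n}^{j,n}$, $I:=I_{k+1}$ and $b_j:=1+|c_0^{j,n}|$. We have $\frac1n\sum_jb_j^2\le C$, and hence $\frac1n\sum_jb_j^3\le C\sqrt n$. By \eqref{eq:move}, it holds that $|A_i(\theta^j)|\le Cb_j$ and $\|r\|\le C$. This proves the bound on $\xi_{k+1}$.

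The update moves neuron $j$ by at most $Cb_j\|r\|/n$. On the segment between its old and new position, $A_i$ has Lipschitz constant at most $Cb_j$. Taylor's formula therefore gives
$$r^n_{(k+1)/n,i}=r_i-\frac{r_I}{n^2}\sum_{j\le n}A_i(\theta^j)^\top A_I(\theta^j)+\rho_i,\qquad|\rho_i|\le\frac{C\|r\|^2}{n^3}\sum_{j\le n}b_j^3\le Cn^{-3/2}\|r\|.$$
The middle term is at most $C\|r\|/n$ in absolute value. Squaring and summing with the weights $\pi_i$, we obtain
$$\|r^n_{(k+1)/n}\|^2\le\|r\|^2\big(1-2\xi_{k+1}/n+Cn^{-3/2}\big).$$
The assertion follows from $1+u\le e^u$.
\end{proof}

\end{document}
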